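\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dep}{\operatorname{depth}}

\title{Almost spanning trees in the cube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Which trees are subgraphs of the $n$-dimensional cube $Q_n$? In 1985 Bhatt and
Ipsen conjectured that every binary tree with at most $2^n$ vertices is a
subgraph of $Q_{n+1}$.

We prove this conjecture for all sufficiently large $n$. More generally, we show
that a tree of maximum degree at most $4$ is a subgraph of $Q_n$ whenever each of
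its colour classes has at most $(1-o(1))2^{n-1}$ vertices. This gives the
asymptotic form of a conjecture of Havel on spanning trees of the cube. The
corresponding statement for maximum degree $5$ is false.
\end{abstract}

\section{Introduction}

The cube $Q_n$ is the graph on $\Z_2^n$ in which each $x$ is joined to
$x+e_1,\ldots,x+e_n$. It is a classical fact that $Q_n$ contains a path with $2^n$
vertices. Which other large trees of small maximum degree does it contain?

Call a tree \emph{binary} if its maximum degree is at most $3$. Since $Q_n$ is
bipartite with classes of size $2^{n-1}$, a spanning tree of $Q_n$ has colour
classes of equal size. In 1984 Havel \cite{havel} conjectured that every binary
tree with two colour classes of size $2^{n-1}$ is a subgraph of $Q_n$. For binary
trees with arbitrary colour classes, Bhatt and Ipsen \cite{bi} conjectured that
one spare dimension always suffices.

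Havel's conjecture is known for special families, such as caterpillars \cite{hl}.
For general binary trees with $M$ vertices, the best bound we know of is due to
Wagner \cite{wagner}, who embedded them in cubes with $O(M\log M)$ vertices. Cubes
of linear size are known to suffice if edges may be stretched. An injection into
the cube has \emph{dilation} at most $d$ if it sends adjacent vertices to vertices
at distance at most $d$. Bhatt, Chung, Leighton and Rosenberg \cite{bclr} obtained
bounded dilation in a cube of linear size, and Monien and Sudborough \cite{ms}
obtained dilation $3$. See also \cite{hm}.

We show that for large $n$ there is no need to stretch any edge, and that the
dimension predicted by Bhatt and Ipsen is correct.

\begin{thm}\label{bithm}
For all sufficiently large $n$, every binary tree with at most $2^n$ vertices is
a subgraph of $Q_{n+1}$.
\end{thm}

Any tree with $2^n$ vertices and unequal colour classes shows that $n+1$ cannot be
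lowered. Theorem \ref{bithm} is a consequence of the following result, which
contains the asymptotic form of Havel's conjecture.

\begin{thm}\label{main}
Let $\eps>0$ and let $n$ be sufficiently large in terms of $\eps$. Let $T$ be a
tree of maximum degree at most $4$, each of whose colour classes has at most
$(1-\eps)2^{n-1}$ vertices. Then $T$ is a subgraph of $Q_n$.
\end{thm}

We will see that neither can $4$ be replaced by $5$ here, nor $\eps$ by $0$. A
companion conjecture of Bhatt and Ipsen asks for dilation $2$ with no spare
dimension. We obtain this asymptotically.

\begin{cor}\label{dilation}
Let $\eps>0$ and let $n$ be sufficiently large. Every tree of maximum degree at
most $4$ with at most $(1-\eps)2^n$ vertices has an injection into $Q_n$ of
dilation at most $2$, under which all but $O(1/\eps)$ edges are sent to edges.
\end{cor}

Section 2 outlines the proof of Theorem \ref{main}, which occupies Sections 3--6.
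In Section 7 we prove Corollary \ref{dilation}, give the examples just mentioned
and discuss what remains open.

\section{Overview}

Throughout, $N=2^{n-1}$, and asymptotic notation refers to $n\to\infty$ with all
named constants fixed. An \emph{embedding} is an injective homomorphism. The edge
from $x$ to $x+e_i$ has \emph{direction} $i$.

One would like to cut $T$ into pieces of bounded size and to pack these into
$Q_n$ using a hypergraph matching theorem. However, a packing gives no control
over where the pieces land, and so no way of reassembling $T$. Long \cite{long},
in showing that subgraphs of $Q_n$ of minimum degree $d$ contain paths with $2^d$
vertices, meets the same obstacle when he splits the cube along a direction and
finds a path on each side. Our remedy, like his, is to ask for more: each
piece must be found between at most two \emph{terminals} that are prescribed in
advance. Our terminals will lie in a small tree $S$, the \emph{skeleton} of $T$.

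Where should the skeleton go? It must be spread so evenly that no part of the cube
is asked to hold more pieces than it has room for. There is little time to achieve
this, as $T$ may have depth less than $n$, while a simple random walk on $Q_n$
needs order $n\log n$ steps to mix. We therefore split the cube along one group of
directions at a time, sending the descendants of a vertex to random subcubes of
this splitting. A group of $m$ directions uses up only about $m/2$ levels of the
tree. Random maps of trees into cubes were studied by Bhatt and Cai \cite{bc}, and
the idea of randomizing the coordinates in cyclic order appears in the work of
Leighton, Newman, Ranade and Schwabe \cite{lnrs}.

A map of this kind is not injective. To avoid collisions we reserve a few levels
for edges whose directions are chosen adaptively. Each such choice introduces a
small bias, which must not be allowed to accumulate. We prevent this by using
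other levels to cancel earlier choices, so that the position of any one vertex
involves at most $13$ of them.

To state the outcome we need some notation. A \emph{ternary tree} is a rooted tree
in which every vertex has at most three children. Any tree of maximum degree at
most $4$ becomes ternary when rooted at a leaf. Every vertex counts as its own
ancestor and descendant. The \emph{level} of an edge is the depth of its lower
end.

\begin{dfn}
An edge of a ternary tree is a \emph{steering edge} if its level is $1$ or $4$
modulo $100$, a \emph{cancelling edge} if its level is $2$ or $3$ modulo $100$,
and a \emph{guide edge} otherwise.
\end{dfn}

Let $W_j(x,u)$ be the probability that a simple random walk on $Q_n$ from $x$ is at
$u$ after $j$ steps. Then $W_j$ is symmetric, $W_j\le 1/n$ for $j\ge1$, and
$W_j\le 3/n^2$ for $j\ge 3$. Also $W_{j+1}(x,u)$ is the average of $W_j(x,u')$ over
the neighbours $u'$ of $u$. Hence, for any multiset $X$ of vertices,
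\begin{equation}\label{mono}
\max_u\sum_{x\in X}W_j(x,u)\quad\text{is non-increasing in }j.
\end{equation}

In the next statement, $v\in R$ should be thought of as a vertex of $T$ that will
later be placed $j(v)$ random steps away from its terminal $a(v)$.

\begin{prop}\label{skeleton}
For every $\delta\in(0,1)$ there is $\eta>0$ such that the following holds for each
$L$ and all sufficiently large $n$. Let $S$ be a ternary tree with $|S|\le\eta N$
and let $0\le\rho\le1$. Let $R$ be a set, with a vertex $a(v)\in S$ and an integer
$j(v)\ge3$ given for each $v\in R$. Suppose that each vertex of $S$ equals $a(v)$
for at most $L$ elements $v$, and that $\dep(a(v))+j(v)$ takes each parity for at
most $\rho N$ elements $v$. Then there is an embedding $f\colon S\to Q_n$ such that,
for every $u\in Q_n$ and every direction $i$:
\begin{itemize}
\item[\emph{(i)}] $\sum_{a\in S}W_1(f(a),u)\le\delta$;
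\item[\emph{(ii)}] $\sum_{v\in R}W_{j(v)}(f(a(v)),u)\le\rho+\delta$;
\item[\emph{(iii)}] $\sum W_3(f(a),u)\le 15/n$, where the sum is over the steering
edges $aa'$, with upper end $a$, for which $f(a')=f(a)+e_i$.
\end{itemize}
\end{prop}

We construct the skeleton in Section 3 and prove Proposition \ref{skeleton} in
Sections 4 and 5. The pieces are embedded in Section 6. We first record the
deduction of Theorem \ref{bithm}.

\begin{proof}[Proof of Theorem \ref{bithm}]
Every edge of a binary tree $T$ meets each colour class, so each class has at least
$(|T|-1)/3$ vertices. If $|T|\le 2^n$, each class therefore has at most
$(2^{n+1}+1)/3\le\frac34 2^n$ vertices. Apply Theorem \ref{main} in dimension $n+1$
with $\eps=1/4$.
\end{proof}

\section{The Skeleton}

The following is a version of the standard decomposition of a tree into small
subtrees, each attached to the rest at no more than two places.

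\begin{lem}\label{decomp}
Let $\eta>0$, let $\ell=\lceil 1000/\eta\rceil$ and let $n$ be large. For every
ternary tree $T$ with $|T|\le 2N$ there is a ternary tree $S$ with
$V(S)\subseteq V(T)$ and $|S|\le\eta N$ such that:
\begin{itemize}
\item[\emph{(i)}] $S$ contains every edge of $T[V(S)]$, and each vertex of $S$ has
depths of the same parity in $S$ and in $T$;
\item[\emph{(ii)}] each component of $T-V(S)$ has at most $3\ell^2$ vertices, and
its top vertex has a parent $a\in S$;
\item[\emph{(iii)}] each such component sends at most one further edge to $V(S)$.
If it does, to $a'$ say, then $aa'$ is a steering edge of $S$ with upper end $a$,
and the $a$--$a'$ path in $T$ has odd length at least $9$.
\end{itemize}
\end{lem}

\begin{proof}
If $|T|\le\ell$, let $S$ be the root. Otherwise the vertices with more than $\ell$
descendants form a subtree $T'$ containing the root. At most $|T|/\ell$ vertices
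of $T'$ have no child in $T'$, and fewer than this have at least two. Mark all of
these and the root. By marking at most $|T|/\ell$ further vertices, we divide $T'$
into descending paths of length at most $\ell$, with marked ends and unmarked
interiors. At most $4|T|/\ell\le 8N/\ell$ vertices are marked.

Starting from the root, we build $S$ by treating these paths from the top down. A
path of length less than $120$ is put into $S$. From a longer path we first take an
initial segment of length less than $100$, ending at a vertex $a$ whose depth in
$S$ is divisible by $100$. Let $a'$ be whichever of the last two vertices of the
path is at odd distance from $a$. We add to $S$ a new edge $aa'$ and the part of the
path from $a'$ onwards.

Then $|S|\le 120\cdot 8N/\ell\le\eta N$, and (i) holds. A component of $T-V(S)$ is
either a subtree with at most $\ell$ vertices hanging from a vertex of $S$, or
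consists of the interior of an $a$--$a'$ path as above with at most two such
subtrees hanging from each of its vertices. This gives (ii) and (iii).
\end{proof}

We call the components of $T-V(S)$ \emph{pieces}. The \emph{terminals} of a piece
are $a$ and, if it exists, $a'$.

\section{The Guide}

In this section and the next, $S$ is a ternary tree. We assign random directions
to its guide edges.

Put $m=n/100$. Divide the directions $4,\ldots,n$ into \emph{windows}
$I_0,\ldots,I_{99}$, each of size $m+O(1)$. A \emph{period} is a set of levels of the
form $\{100k+1,\ldots,100k+100\}$. Group the periods, in order, into \emph{epochs} of
\[
r=\left\lceil (m/2+3m^{2/3})/96\right\rceil
\]
periods each, so that an epoch has $(25/48+o(1))m$ levels. The epochs use the
windows in cyclic order.

A \emph{station} is a vertex of depth $4$ modulo $100$. Each guide edge
\emph{belongs} to the nearest station above it, and fewer than $3^{100}$ edges belong
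to any station. Working from the top down, we make the following choices at each
station $y$, using fresh randomness. Here $I$ is the window of the current epoch.
\begin{itemize}
\item If $y$ is in the first period of its epoch, choose $w$ with distribution
$\mathrm{Bin}(|I|,1/2)$ conditioned on $\bigl|w-|I|/2\bigr|\le m^{2/3}$. Below $y$,
the edges in the last level of each of the first $96r-w$ periods of this epoch are
called \emph{idle}. The other guide edges below $y$ in this epoch are called
\emph{active}.
\item Give the active edges belonging to $y$ distinct directions, chosen uniformly
from those directions of $I$ not yet used in this epoch on the path from the root
to $y$.
\item Give the idle edges belonging to $y$ directions from $\{1,2,3\}$, uniformly
subject to edges with the same upper end receiving different directions.
\end{itemize}
For large $n$ we have $m^{2/3}\le 96r-w\le5m^{2/3}<r$, so these choices make sense.

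Consider a fixed descending path. Its directions in different epochs are
independent. In a complete epoch it has $w$ active edges and, given $w$, their
directions form a uniformly random sequence of distinct elements of $I$. Its idle
edges have independent uniform directions in $\{1,2,3\}$.

Finally let $x_0$ be an independent uniformly random even vertex of $Q_n$. For
$a\in S$, let $\phi(a)$ be $x_0$ plus the sum of the vectors $e_i$, one for each guide
edge on the path from the root to $a$, where $i$ is the direction of that edge. We
refer to all of these random choices together as the \emph{guide}.

Note that $\phi$ is injective on the subtree formed by the edges belonging to one
station. Indeed, two of its vertices that agree in coordinates $4,\ldots,n$ are
joined by a path of idle edges, and such a path has one edge or two edges of
different directions.

The next lemma says that the guide spreads out faster than a ternary tree can
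grow, until it has filled the cube. Put $t_0=20000$ and $\tau=0.53n$.

\begin{lem}\label{mixing}
Let $p$ be an ancestor of $a$ at distance $t\ge t_0$, and let $p'$ be the child of
$p$ towards $a$. Condition on $x_0$ and on the choices made at a set of stations
which includes all stations that are ancestors of $p$, but no descendant of $p'$.
Then for every $x\in Q_n$, the conditional probability that $\phi(a)=x$ is at most
\[
n^{-10}3^{-t}\quad\text{if }t\le\tau,\qquad\qquad
(1+o(1))/N\quad\text{if }t>\tau.
\]
\end{lem}

\begin{proof}
Let $P$ be the $p$--$a$ path, and call the stations on $P-p$ \emph{new}. The choices
at new stations are still made according to the rules above.

Suppose first that $t>\tau$. Since $101$ epochs have fewer than $0.527n$ levels,
$P$ contains $100$ consecutive complete epochs, one for each window. Condition on
the choices in all other epochs. In the epoch with window $I$, the set of active
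directions on $P$ equals any given subset of $I$ with probability at most
$(1+o(1))2^{-|I|}$. So $\phi(a)$ agrees with $x$ in coordinates $4,\ldots,n$ with
probability at most $(1+o(1))2^{-(n-3)}$. Given these sets, the idle edges of $P$ in
these epochs perform a simple random walk on $Q_3$ with at least $m^{2/3}$ steps.
This ends at any given point with probability at most $1/4+o(1)$, and the second
bound follows.

Now suppose that $t\le\tau$. Condition on all the values $w$ along $P$. Consider
the first $100$ epochs that meet $P$, or all of them if there are fewer. They use
different windows, and they contain at least $\min(t,0.51n)\ge0.96t$ edges of $P$.
Let $s_k$ be the number of active edges of $P$ that lie in the $k$th of these epochs
and belong to new stations. Then
\[
\sum_k s_k\ge0.95\cdot0.96t-200\ge0.9t .
\]
Put $M=\lfloor0.49m\rfloor$. We have $s_k\le w\le0.51m$, and the directions of these
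$s_k$ edges form a uniformly random $s_k$-subset of a set of size at least
$|I|-(w-s_k)\ge M+s_k$. These subsets are independent. Once we condition on the idle
directions and on all later epochs, they are determined by $\phi(a)$. So the
required probability is at most $\prod_k\binom{M+s_k}{s_k}^{-1}$.

The sequence $b(s)=\log_2\binom{M+s}{s}-1.9s$ is concave. For large $n$ it satisfies
$b(0)=0$, $b(11)\ge10\log_2n$ and $b(\lfloor0.51m\rfloor)\ge m/100$. The last
inequality holds as the binary entropy of $0.51$ exceeds $0.99$, while
$1.9\cdot0.51<0.97$. Thus $b(s_k)\ge0$ for all $k$, and $b(s_k)\ge10\log_2n$ if
$s_k\ge11$. Some $s_k$ is at least $11$, since $t\ge t_0$. The product is therefore at
most $n^{-10}2^{-1.9\cdot0.9t}\le n^{-10}3^{-t}$.
\end{proof}

\section{Removing the Collisions}

We now deal with the steering and cancelling edges, and prove Proposition
\ref{skeleton}. Given $\delta$, fix $\theta\in(0,\delta)$ with
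$(1-\theta)^{-13}\le1+\delta/3$, and put $\lambda=\theta/3^{101}$.

A \emph{symbol} $\sigma$ is a name for a direction $z_\sigma$, called its
\emph{value}. Each steering edge is a symbol, with a value to be chosen. There are
also $12$ initial symbols with the fixed values $1,\ldots,12$. We define a set $Z(a)$
of symbols for each $a\in S$, depending only on $S$, as follows. The root receives
the initial symbols. On descending a steering edge we add that edge to the set,
and on descending a guide edge we leave the set unchanged.

For the cancelling edges, let $y'$ have depth $1$ modulo $100$ and let $y$ be its
parent. Inductively $|Z(y)|=12$. There are at most $3+9=12$ edges in the two levels
below $y'$. Assign to these edges distinct symbols from $Z(y)$, and on descending
one of them remove its symbol from the set. During each period the size of the set
thus runs through $12,13,12,11,12$. Define
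\begin{equation}\label{fdef}
f(a)=\phi(a)+\sum_{\sigma\in Z(a)}e_{z_\sigma}.
\end{equation}
Whatever the values are, $f$ is a homomorphism and $f(a)$ has the parity of
$\dep(a)$.

Deleting the steering edges breaks $S$ into \emph{blocks}, each with at most
$3^{100}$ vertices. The root forms a block by itself. Every other block hangs from a
steering edge $\sigma$, and we denote it by $B_\sigma$. For $a\in B_\sigma$ we have
$\sigma\in Z(a)$, and all other steering edges in $Z(a)$ lie above $\sigma$. So once
the earlier values are known, the choice of $z_\sigma$ simply translates
$f(B_\sigma)$ by $e_{z_\sigma}$.

First choose the guide, and then treat the steering edges one at a time in order of
level. Let $\sigma$ have upper end $y$. A direction is \emph{good} for $\sigma$ if it
differs from the values of the symbols in $Z(y)$, and if taking it as $z_\sigma$
makes $f(B_\sigma)$ disjoint from the images of all earlier blocks. If there are at
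least $(1-\theta)n$ good directions, choose $z_\sigma$ uniformly from them. Otherwise
say that the process \emph{fails}, choose $z_\sigma$ uniformly from all directions,
and continue.

If the process never fails then $f$ is an embedding. Indeed, different blocks have
disjoint images. The cancelling edges in one block have distinct directions, and
on a block of guide edges $f$ is a translate of $\phi$. Moreover, whether or not the
process fails, any $k$ distinct steering edges satisfy
\begin{equation}\label{spread}
\Prob\bigl(z_{\sigma_1}=i_1,\ldots,z_{\sigma_k}=i_k\mid\text{guide}\bigr)
\le\bigl((1-\theta)n\bigr)^{-k}.
\end{equation}

Since each $f(a)$ involves few values, (\ref{spread}) allows us to bound high
moments using the randomness of the guide alone. Call a tuple of vertices of $S$
\emph{separated} if its entries are pairwise at distance greater than $2t_0$. Put
$C=t_0^23^{t_0}$.

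\begin{lem}\label{moments}
For each $a\in S$ let $g_a\colon V(Q_n)\to[0,\gamma]$, and let $h_a$ be the sum of
$g_a$ over the vertices with the parity of $\dep(a)$. Suppose that $h_a\le h$ for all
$a$. Put $Y_a=g_a(f(a))$ and $\mu=\sum_ah_a/N$. Then for every $q\ge1$,
\[
\sum_{a_1,\ldots,a_q\in S}\E\,Y_{a_1}\cdots Y_{a_q}
\le(1+\delta/3)^{q}\Bigl((1+o(1))\mu+q\bigl(C\gamma+hn^{-8}\bigr)\Bigr)^q,
\]
where the $o(1)$ term depends only on $n$. If the sum is restricted to separated
tuples then the term $C\gamma$ may be omitted.
\end{lem}

\begin{proof}
Fix a tuple. By (\ref{fdef}), the product $\prod_iY_{a_i}$ is a non-negative
function of the guide and of the values of at most $13q$ specified steering edges.
By (\ref{spread}),
\[
\E\prod_iY_{a_i}\le(1-\theta)^{-13q}\max_z\E_z\prod_iY_{a_i}
\le(1+\delta/3)^q\max_z\E_z\prod_iY_{a_i}.
\]
Here $\E_z$ is expectation over the guide when the symbols in (\ref{fdef}) are given
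arbitrary fixed values $z$. Under $\E_z$, each $f(a)$ is a fixed translate of
$\phi(a)$.

For $a,b\in S$ with $\dep(a)\ge\dep(b)$, let $t(a,b)$ be the distance from $a$ to the
lowest common ancestor of $a$ and $b$, and set
\[
K(a,b)=\begin{cases}
\gamma&\text{if }t(a,b)<t_0,\\
hn^{-10}3^{-t(a,b)}&\text{if }t_0\le t(a,b)\le\tau.
\end{cases}
\]
Set $K(a,b)=0$ for all other pairs. If $t(a,b)=t$ then the common ancestor is within
distance $t$ of $b$, so given $b$ there are at most $(t+1)3^t$ such $a$. Hence
\begin{equation}\label{kappa}
\sum_aK(a,b)\le\kappa:=C\gamma+hn^{-8}.
\end{equation}

Go through the entries of the tuple in order of increasing depth. For each, reveal
$x_0$ and the choices at all stations among its ancestors; this determines its
factor $Y_{a_i}$. The factor of the first entry has expectation $h_{a_i}/N$, because
$x_0$ is uniform. For a later entry $a_i$, choose an earlier entry $a_j$ minimizing
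$t=t(a_i,a_j)$. If $t\ge t_0$, Lemma \ref{mixing} applies with $p$ the lowest common
ancestor of $a_i$ and $a_j$. So the conditional expectation of $Y_{a_i}$ is at most
$(1+o(1))h_{a_i}/N$ if $t>\tau$, and at most $K(a_i,a_j)$ otherwise. In the latter
case make $j$ the parent of $i$. This defines a rooted forest on $\{1,\ldots,q\}$,
depending only on the tuple. It follows that
\[
\E_z\prod_iY_{a_i}\le\sum_F\ \prod_{i\text{ a root}}\frac{(1+o(1))h_{a_i}}{N}
\prod_{i\text{ not a root}}K(a_i,a_{F(i)}),
\]
where $F$ runs over all rooted forests on $\{1,\ldots,q\}$ and $F(i)$ is the parent
of $i$.

For fixed $F$ with $k$ roots, sum over all tuples, working from the leaves of $F$
upwards. By (\ref{kappa}) the result is at most $((1+o(1))\mu)^k\kappa^{q-k}$. There
are at most $\binom qkq^{q-k}$ such forests, and the binomial theorem gives the
first claim. In a separated tuple all the relevant values $t(a_i,a_j)$ exceed $t_0$,
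so we may replace $\gamma$ by $0$ in the definition of $K$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{skeleton}]
We show that, if $\eta$ is small enough, $f$ has all the required properties with
probability $1-o(1)$.

(i) Say that $u$ is \emph{crowded} if more than $\lambda n$ vertices of $S$ are mapped
to neighbours of $u$. A ball of radius $2t_0$ in $S$ has at most $4^{2t_0+1}$
vertices. So if $u$ is crowded, we can greedily select $q=\lceil cn\rceil$ of these
vertices forming a separated tuple, where $c=\lambda4^{-2t_0-1}$. All $q!$ orderings
of this tuple are separated.

Apply Lemma \ref{moments} with every $g_a$ the indicator function of the
neighbourhood of $u$. We may take $h=n$, and $\mu\le\eta n$. Thus
\[
\Prob(u\text{ is crowded})\le\frac{(2\eta n)^q}{q!}
\le\left(\frac{2e\eta}{c}\right)^{q}\le4^{-n},
\]
provided $\eta$ is small enough in terms of $c$, and hence of $\delta$. So with
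probability $1-o(1)$ no vertex is crowded. This gives (i), as $\lambda\le\delta$. It
also shows that at each step at most $12+3^{100}\lambda n\le\theta n$ directions were
not good. The process therefore never failed, and $f$ is an embedding.

(ii) Fix $u$ and take $g_a(x)=\sum_{v:\,a(v)=a}W_{j(v)}(x,u)$. Then $h_a$ counts those
$v$ with $a(v)=a$ for which $\dep(a)+j(v)$ has the parity of $u$. Thus $\mu\le\rho$,
and we may take $h=L$ and $\gamma=3L/n^2$. With $q=\lfloor n^{3/2}\rfloor$, Lemma
\ref{moments} gives
\[
\E\Bigl(\sum_aY_a\Bigr)^q\le\bigl((1+\delta/3)(\rho+o(1))\bigr)^q
\le(\rho+\delta/2)^q .
\]
By Markov's inequality, (ii) fails at $u$ with probability at most
$(1-\delta/4)^q=o(2^{-n})$.

(iii) Fix $u$ and $i$. For a steering edge $\sigma$ with upper end $a$, put
$c_\sigma=n^2W_3(f(a),u)/3\in[0,1]$. This number is known before $z_\sigma$ is chosen,
and $z_\sigma=i$ with conditional probability at most $2/n$. The conditional
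expectation of $\exp(c_\sigma\mathbf 1[z_\sigma=i])$ is therefore at most
$\exp(4c_\sigma/n)$. Multiplying these bounds and using Markov's inequality, with
probability at least $1-e^{-n}$ we have
\[
\sum_{\sigma:\,z_\sigma=i}c_\sigma\le n+\frac4n\sum_\sigma c_\sigma .
\]
With probability $1-o(1)$ this holds for all $n2^n$ pairs $(u,i)$. Each vertex is
the upper end of at most three edges, so (i) and (\ref{mono}) give
$\sum_\sigma c_\sigma\le n^2$. The right hand side is then at most $5n$, which is
(iii).
\end{proof}

\section{Embedding the Pieces}

Let $T$ and $S$ be as in Lemma \ref{decomp}. Each piece has to be placed at random
between its terminals while avoiding the skeleton. We again use symbols, so that
the bias caused by this avoidance does not accumulate. Different pieces use
different symbols, none of which occurs in Section 5.

\begin{lem}\label{labels}
To each vertex $v$ of a piece we can assign a terminal $a(v)$ of that piece and a
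set $Z(v)$ of between one and four symbols, such that the following hold.
\begin{itemize}
\item[\emph{(i)}] For every embedding $f$ of $S$ and all values of the symbols, the
formula
\begin{equation}\label{extend}
f(v)=f(a(v))+\sum_{\sigma\in Z(v)}e_{z_\sigma}
\end{equation}
sends each edge of $T$ meeting the piece to an edge of $Q_n$. Also
$\dep(a(v))+|Z(v)|$ has the parity of the depth of $v$ in $T$.
\item[\emph{(ii)}] The piece has no more symbols than vertices. They can be ordered
so that each is the last symbol of $Z(v)$ for at most $9$ vertices $v$.
\item[\emph{(iii)}] If $v\ne v'$ and $Z(v)=Z(v')$, then $a(v)\ne a(v')$ and
$|Z(v)|\ge3$.
\item[\emph{(iv)}] Each terminal equals $a(v)$ for at most four vertices $v$ of the
piece with $|Z(v)|\le2$.
\end{itemize}
\end{lem}

\begin{proof}
We work from the top of the piece down, ordering the symbols by their time of
introduction. The top vertex receives its parent $a$ as terminal, and a single new
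symbol. The children of a vertex $v$ in the piece inherit its terminal, and receive
sets as follows.
\begin{itemize}
\item If $|Z(v)|\le3$, each child receives $Z(v)$ together with a new symbol of its
own.
\item If $|Z(v)|=4$, each child receives $Z(v)$ with one of its first three symbols
removed, different children losing different symbols.
\end{itemize}

If there is a second terminal $a'$, we make three exceptions. Let
$av_1\cdots v_sa'$ be the path between the terminals, so that $s\ge8$ is even. The
rules give $|Z(v_{s-4})|=4$, and the last symbol $\sigma$ of this set is introduced at
$v_{s-4}$. We give $v_{s-3}$ the same set, but the terminal $a'$. The vertex
$v_{s-2}$ loses one of the first three symbols by the usual rule. We let $v_{s-1}$
lose a second of them and $v_s$ the third, so that $Z(v_s)=\{\sigma\}$.

Along every edge of the piece, either one symbol is added or removed, or the
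terminal changes from $a$ to its neighbour $a'$ in $S$. This gives (i). A symbol is
last only at the vertex where it is introduced and possibly at the children of that
vertex, except that $\sigma$ is also last at the children of $v_{s-3}$ and at
$v_{s-1}$ and $v_s$. This gives (ii). Among the vertices with a given last symbol,
those with the same terminal have different sets. Both terminals occur only for
$\sigma$, and then the sets with terminal $a$ have size $3$ or $4$. This gives (iii).
Finally, the vertices with $|Z(v)|\le2$ are the top vertex and its children, with
terminal $a$, and $v_{s-1}$, $v_s$ and at most two children of $v_s$, with terminal
$a'$.
\end{proof}

To make the pieces disjoint from each other we use the following theorem of
Delcourt and Postle \cite{dp}, which extends Kahn's theorem on list edge-colouring
\cite{kahn}. It is their bipartite matching theorem in the case where no
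submatchings are forbidden.

\begin{thm}\label{matching}
For all $k\ge2$ and $\beta,\xi>0$, the following holds for all sufficiently large
$D$. Let $\mathcal H$ be a hypergraph on the disjoint union of $A$ and $B$, in which
every edge has at most $k$ vertices, exactly one of them in $A$. Suppose that every
vertex of $A$ has degree at least $(1+\xi)D$, every vertex of $B$ has degree at most
$D$, and every two vertices lie together in at most $D^{1-\beta}$ edges. Then
$\mathcal H$ has a matching covering $A$.
\end{thm}

Repeated edges may be allowed here, since we can add to each edge a new vertex of
$B$ lying in no other edge.

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $\eps<1$. Put $\delta=\eps/200$, take $\eta$ from Proposition
\ref{skeleton}, root $T$ at a leaf, and apply Lemmas \ref{decomp} and \ref{labels}.
Put $L=12\ell^2$ and $j(v)=|Z(v)|$, and let $R$ be the set of vertices $v$ of pieces
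with $j(v)\ge3$. Each vertex of $S$ is a terminal of at most four pieces. By this
and Lemma \ref{labels}(i), Proposition \ref{skeleton} applies with $\rho=1-\eps$. Fix
the resulting embedding $f$ of $S$.

Write $\omega(v,u)=W_{j(v)}(f(a(v)),u)$. By Lemma \ref{labels}(iv), parts (i) and (ii)
of Proposition \ref{skeleton}, and (\ref{mono}), every $u\in Q_n$ satisfies
\begin{equation}\label{load}
\sum_{v\in V(T)\setminus V(S)}\omega(v,u)\le(1-\eps+\delta)+16\delta.
\end{equation}

We place a piece at random by choosing the values of its symbols in order and using
(\ref{extend}). Each choice determines the positions of at most $9$ vertices. By
Proposition \ref{skeleton}(i), for each of these vertices at most $\delta n$ values
would put it in $f(S)$. So at least $n'=\lceil(1-9\delta)n\rceil$ values keep all of
them out of $f(S)$, and we choose uniformly from the smallest $n'$ such values. By
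adding dummy choices, we arrange that every piece has exactly $D_0=(n')^L$ equally
likely outcomes.

Any $k$ symbols take specified values with probability at most
$((1-9\delta)n)^{-k}$. Comparing with independent uniform values, we obtain
\begin{equation}\label{one}
\Prob(f(v)=u)\le(1-9\delta)^{-4}\omega(v,u).
\end{equation}
Similarly, if $v$ and $v'$ lie in the same piece and $Z(v')\not\subseteq Z(v)$, then
\begin{equation}\label{two}
\Prob(f(v)=u,\ f(v')=u')\le(1-9\delta)^{-8}\omega(v,u)/n,
\end{equation}
since the value of a symbol in $Z(v')\setminus Z(v)$ is determined by $u'$ and the
other values. Taking $u'=u$ and summing over $u$, two vertices of a piece with
different sets collide with probability $O(1/n)$. Two vertices with the same set
never collide, by Lemma \ref{labels}(iii). Thus $(1-o(1))D_0$ outcomes are injective.

Let $A$ be the set of pieces and let $B=V(Q_n)\setminus f(S)$. For each injective
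outcome of each piece, let $\mathcal H$ have an edge consisting of that piece and
the vertices of its image. Put $D=(1-\eps/2)D_0$. Every vertex of $A$ has degree at
least $(1+\eps/4)D$. By (\ref{load}) and (\ref{one}), every vertex of $B$ has degree at
most
\[
\frac{1-\eps+17\delta}{1-36\delta}\,D_0\le D.
\]

It remains to bound the number of edges containing two given vertices. For a piece
and a vertex of $B$ this is $O(D_0/n)$, by (\ref{one}). For distinct $u,u'\in B$ it is
at most
\[
D_0\sum\Prob(f(v)=u,\ f(v')=u'),
\]
where the sum is over ordered pairs of distinct vertices lying in a common piece.
The pairs with $Z(v)\ne Z(v')$ contribute $O(1/n)$ to the sum, by (\ref{load}) and
(\ref{two}), with the roles of $v$ and $v'$ exchanged where necessary.

Suppose instead that $Z(v)=Z(v')$. By Lemma \ref{labels}(iii), the piece has two
terminals $a$ and $a'$, and $f(v)+f(v')=f(a)+f(a')$. So the pair contributes only if
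$u+u'=e_i$ for some $i$ and the steering edge $aa'$ has direction $i$. One of $v,v'$
has terminal $a$, so by (\ref{one}) the contribution is
$O\bigl(W_j(f(a),u)+W_j(f(a),u')\bigr)$ for some $j\in\{3,4\}$. Each steering edge
accounts for boundedly many pairs. By Proposition \ref{skeleton}(iii) and
(\ref{mono}), these pairs also contribute $O(1/n)$ in total.

As $D=\Theta(n^L)$, any two vertices of $\mathcal H$ lie in at most $D^{1-1/(2L)}$
edges. Theorem \ref{matching} now gives a matching covering $A$. This places the
pieces injectively, disjointly from each other and from $f(S)$. By Lemmas
\ref{decomp}(i) and \ref{labels}(i), the result is an embedding of $T$ in $Q_n$.
\end{proof}

\section{Consequences and Open Problems}

The condition on the colour classes in Theorem \ref{main} can be met by subdividing
a few edges.

\begin{proof}[Proof of Corollary \ref{dilation}]
Root $T$ at a leaf, and repeatedly cut off a lowest subtree with more than
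$\eps N/16$ vertices. This deletes at most $32/\eps$ edges and leaves components with
at most $\eps N/4$ vertices each. Properly $2$-colour the components one at a time,
always giving the larger class the colour used less so far. The two colours then
differ in size by at most $\eps N/4$. Restore the deleted edges, subdividing once
each edge whose ends have the same colour. For large $n$ the resulting tree has
colour classes of size at most $(1-\eps/2)N$, and Theorem \ref{main} applies to it.
\end{proof}

Theorem \ref{main} also shows that every tree of maximum degree at most $4$ with $M$
vertices is a subgraph of a cube with $O(M)$ vertices. In particular, the least
dimension of a cube containing the complete ternary tree of depth $h$ is
$h\log_23+O(1)$. This may be compared with the upper bound $(5/3+o(1))h$ of
Bezrukov \cite{bez}.

How far can the hypotheses of Theorem \ref{main} be relaxed?

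\begin{prop}\label{sharp}
Theorem \ref{main} is false for maximum degree $5$ whenever $\eps<1/2$. For maximum
degree $4$ it is false with $\eps=0$.
\end{prop}

\begin{proof}
Take two copies of the first $M$ vertices, in breadth-first order, of the infinite
rooted tree in which every vertex has $b$ children, and join their roots. The
resulting tree has maximum degree at most $b+1$ and two colour classes of size $M$.
All its vertices are within distance $\log_bM+2$ of either root.

For $b=4$ and $M=\lfloor(1-\eps)N\rfloor$, a copy in $Q_n$ would lie in a ball of
radius $n/2+2$. Such a ball has only $(1+o(1))N<2M$ vertices. For $b=3$ and $M=N$, a
copy would be spanning, and yet would lie in a ball of radius less than $n$.
\end{proof}

We have not proved the exact form of Havel's conjecture or of the dilation $2$
conjecture, and Theorem \ref{bithm} leaves finitely many values of $n$ untreated.
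The second example above shows that any proof of Havel's conjecture must
distinguish between maximum degrees $3$ and $4$, which ours does not.

For large degrees, the volume of balls forces a dimension larger than $\log_2M$ by a
constant factor. Is this the only obstruction?

\begin{question}
Fix $b\ge4$. Does every tree with $M$ vertices and maximum degree $b+1$ embed in a
cube of dimension $(1+o(1))n$, where $n$ is least such that a ball of radius
$\log_bM$ in $Q_n$ has at least $M$ vertices?
\end{question}

\begin{thebibliography}{99}
\bibitem{bez} S.L. Bezrukov: Embedding complete trees into the hypercube,
\textit{Discrete Appl. Math.} \textbf{110} (2001), 101--119.
\bibitem{bc} S.N. Bhatt and J.-Y. Cai: Take a walk, grow a tree, \textit{Proc. 29th
IEEE Symposium on Foundations of Computer Science} (1988), 469--478.
\bibitem{bclr} S.N. Bhatt, F.R.K. Chung, F.T. Leighton and A.L. Rosenberg: Efficient
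embeddings of trees in hypercubes, \textit{SIAM J. Comput.} \textbf{21} (1992),
151--162.
\bibitem{bi} S.N. Bhatt and I.C.F. Ipsen: How to embed trees in hypercubes, Research
Report YALEU/DCS/RR-443, Yale University, 1985.
\bibitem{dp} M. Delcourt and L. Postle: Finding an almost perfect matching in a
hypergraph avoiding forbidden submatchings, arXiv:2204.08981.
\bibitem{havel} I. Havel: On Hamiltonian circuits and spanning trees of hypercubes,
\textit{\v{C}asopis P\v{e}st. Mat.} \textbf{109} (1984), 135--152.
\bibitem{hl} I. Havel and P. Liebl: One-legged caterpillars span hypercubes,
\textit{J. Graph Theory} \textbf{10} (1986), 69--77.
\bibitem{hm} V. Heun and E.W. Mayr: A new efficient algorithm for embedding an
arbitrary binary tree into its optimal hypercube, \textit{J. Algorithms} \textbf{20}
(1996), 375--399.
\bibitem{kahn} J. Kahn: Asymptotically good list-colorings, \textit{J. Combin. Theory
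Ser. A} \textbf{73} (1996), 1--59.
\bibitem{lnrs} F.T. Leighton, M.J. Newman, A.G. Ranade and E.J. Schwabe: Dynamic tree
embeddings in butterflies and hypercubes, \textit{SIAM J. Comput.} \textbf{21}
(1992), 639--654.
\bibitem{long} E. Long: Long paths and cycles in subgraphs of the cube,
\textit{Combinatorica} \textbf{33} (2013), 395--428.
\bibitem{ms} B. Monien and I.H. Sudborough: Simulating binary trees on hypercubes,
in \textit{VLSI Algorithms and Architectures}, Lecture Notes in Comput. Sci.
\textbf{319}, Springer, 1988, 170--180.
\bibitem{wagner} A.S. Wagner: Embedding arbitrary binary trees in a hypercube,
\textit{J. Parallel Distrib. Comput.} \textbf{7} (1989), 503--520.
\end{thebibliography}
\end{document}
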